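\documentclass[12pt]{article}

\usepackage{amsthm,amssymb,amsmath,amsfonts}
\usepackage[paper=a4paper, top=2.5cm, bottom=2.5cm, left=2.5cm, right=2.5cm]{geometry}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \tr {\mathrm{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Concentration of a log-concave vector via average convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Pr\'ekopa--Leindler inequality gives dimension-free concentration for a random vector whose potential is uniformly convex. We show that the worst case in the definition of the modulus of convexity can be replaced by an average, computed separately in each direction. The result is an infimum convolution inequality with constant $4$ for every log-concave measure, which controls Lipschitz functions in every norm. It proves the conjecture of Lata\l a and Wojtaszczyk whenever the averaged modulus is comparable to the logarithmic Laplace transform, but not in general. As a consequence, we extend Talagrand's two-level concentration inequality and Harg\'e's comparison inequality to all centred log-concave perturbations of the matrix density $\exp(-\mathrm{tr}|x|^\alpha/\alpha)$, $1<\alpha<2$. We also prove that the Brascamp--Lieb inequality remains true, with constant $1$, when the inverse Hessian is replaced by its expectation.
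\end{abstract}

\section{Introduction}

Given a random vector $X$ in $\RR^n$ and a norm, there are two basic questions about the supremum
\[
\Vert X\Vert=\sup_{\Vert t\Vert_*\le 1}\langle X,t\rangle :
\]
how large is its mean, and how far does it stray from its mean? For a Gaussian vector the answers are the majorizing measure theorem and the Gaussian concentration inequality.

For a log-concave vector the first question is now well understood. Eldan and Lehec \cite{EL} bounded $\EE\Vert X\Vert$ in terms of its Gaussian counterpart and of a thin-shell parameter, and the optimal form of this comparison is known \cite{Le,Bi}. By a theorem of Zhao \cite{Zhao}, the one-dimensional marginals determine $\EE\Vert X\Vert$ up to a universal factor, in a way that is stable under comparison of their Laplace transforms. This paper concerns the second question. We look for a dimension-free bound on the deviations, valid in every norm, whose hypothesis can be checked one direction at a time.

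We first fix some notation. A random vector $X$ in $\RR^n$ is \emph{log-concave} if its law $\mu$ has density $e^{-V}$, where the \emph{potential} $V\colon\RR^n\to(-\infty,+\infty]$ is convex and lower semicontinuous. A star denotes the Legendre transform, and
\[
\Lambda_X(\theta)=\log\EE e^{\langle\theta,X-\EE X\rangle}.
\]
Following Maurey \cite{Ma}, we say that $X$ has \emph{property $(\tau)$} with cost $w$ if
\begin{equation}\label{tau}
\EE e^{g(X)}\;\EE e^{-f(X)}\le 1
\end{equation}
for all bounded Borel functions satisfying $g(y)-f(x)\le w(y-x)$. Lata\l a and Wojtaszczyk \cite{LW} conjectured that every symmetric log-concave vector has this property with cost $\Lambda_X^*(\cdot/C)$. This would give, for every $p\ge2$ and every function $f$ which is $1$-Lipschitz for $\Vert\cdot\Vert$,
\begin{equation}\label{lw}
\bigl(\EE|f(X)-\EE f(X)|^p\bigr)^{1/p}\le C\sup_{\Vert t\Vert_*\le1}\bigl(\EE|\langle X,t\rangle|^p\bigr)^{1/p}.
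\end{equation}
They verified the conjecture for product measures and for $\ell_r^n$ balls. The case $p=2$ of \eqref{lw} is the Kannan--Lov\'asz--Simonovits conjecture, which was recently proved \cite{BKL,SZ,BK}. Gaussian concentration in the Euclidean norm is known for subgaussian log-concave vectors \cite{O}. When $f$ is the norm itself, \eqref{lw} is known with the additional term $C\,\EE\Vert X\Vert$ on the right \cite{Zhang}.

For a general norm and a general $p$, the classical source of dimension-free estimates is uniform convexity \cite{GM,Ma,BoL}. At a point $x$ where $V$ is differentiable, set
\[
D_V(x,u)=V(x+u)-V(x)-\langle\nabla V(x),u\rangle,
\qquad
D_V^*(x,\theta)=\sup_{u}\bigl\{\langle\theta,u\rangle-D_V(x,u)\bigr\}.
\]
Both functions take values in $[0,+\infty]$. The second one is large when $V$ is nearly affine at $x$ along some direction correlated with $\theta$. The classical results are governed by the worst case $\sup_xD_V^*(x,\theta)$. This is infinite for every $\theta\neq0$ already when $V(x)=\sum_i|x_i|^\alpha$ with $1<\alpha<2$. We use the \emph{averaged modulus}
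\begin{equation}\label{psi}
\Psi_X(\theta)=\max_{\pm}\ \log\EE\exp D_V^*(X,\pm\theta).
\end{equation}
It is an even, nonnegative, convex function vanishing at $0$. Like $\Lambda_X$, it is an expectation in which the direction $\theta$ is held fixed. Our main theorem reads as follows, where $H(\cdot\,|\,\cdot)$ denotes relative entropy.

\begin{theorem}\label{main}
Let $X$ be a log-concave random vector in $\RR^n$ with law $\mu$. Let $\Psi=\Psi_N$, where either $N=X$, or $N=X+\xi$ for an independent log-concave vector $\xi$. Then any two probability measures $\nu_0,\nu_1$ on $\RR^n$ have a coupling $(Y_0,Y_1)$ such that
\begin{equation}\label{main-ineq}
\EE\,\Psi^*\Bigl(\frac{Y_1-Y_0}{4}\Bigr)\le H(\nu_0\,|\,\mu)+H(\nu_1\,|\,\mu).
\end{equation}
In particular, $X$ has property $(\tau)$ with cost $\Psi^*(\cdot/4)$.
\end{theorem}

\begin{remark}
Since an average is at most a supremum, the theorem contains the inequalities for uniformly convex potentials, up to the constant. Entropy and transport inequalities involving $D_V^*(x,\nabla f(x))$ and $D_V(x,y-x)$ are also known \cite{BoL,CGH,Ge}. In those, the direction is a function of the very point at which convexity is measured, and it may always select the flattest direction available. Theorem~\ref{main} decouples the direction from the point. Its proof uses none of the recent results quoted above.
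\end{remark}

For $p>0$ let $B_p=\{x;\ \Psi^*(x)\le p\}$. This symmetric convex set plays the role that the $L_p$-centroid body has in \cite{LW}.

\begin{corollary}\label{cor}
In the setting of Theorem~\ref{main} the following hold.
\begin{itemize}
\item[(i)] For every Borel set $A$ and every $p>0$, $\ \PP(X\in A)\,\PP(X\notin A+4B_p)\le e^{-p}$.
\item[(ii)] For every norm, every $1$-Lipschitz function $f$ and every $p\ge1$,
\[
\bigl(\EE|f(X)-\EE f(X)|^p\bigr)^{1/p}\le C\sup_{x\in B_p}\Vert x\Vert .
\]
\item[(iii)] If $f$ is Lipschitz and $\Psi(4\nabla f)\le p$ almost everywhere, then $\log\EE e^{f(X)-\EE f(X)}\le p$. In particular $\Lambda_X(\theta)\le\Psi(4\theta)$.
\end{itemize}
\end{corollary}

\begin{remark}
Whenever the reverse estimate $\Psi(\theta)\le\Lambda_X(K\theta)$ holds, we obtain the Lata\l a--Wojtaszczyk conjecture for $X$ with constant $4K$. We fall short of the conjecture in general. For instance, if $X$ has the two-sided exponential law on the line, then $\Psi_X$ is infinite away from the origin.
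\end{remark}

Our application concerns comparison of measures. We say that $X$ is \emph{more log-concave} than $X_0$ if the potential of $X$ is that of $X_0$ plus a convex function. A centred vector that is more log-concave than the standard Gaussian vector $\Gamma$ satisfies Gaussian concentration. Harg\'e \cite{Ha} proved that it also satisfies $\EE\varphi(X)\le\EE\varphi(\Gamma)$ for every convex $\varphi$; see \cite{EL} for another proof. We obtain counterparts of both facts for potentials that have no uniform convexity and no product structure.

Let $\mathcal S$ be the Euclidean space of real symmetric block-diagonal matrices with $m$ blocks of size $d$, with inner product $\tr(xy)$. Write $|x|=(x^2)^{1/2}$ and $\Vert x\Vert_r=(\tr|x|^r)^{1/r}$, and let $S_r\subset\mathcal S$ be the unit ball of this norm. When $d=1$ these are the $\ell_r^m$ balls.

\begin{theorem}\label{harge}
Let $1<\alpha<2$ and $\kappa=d^{1/\alpha-1/2}$. Let $X_0$ have density proportional to $\exp(-\tr|x|^\alpha/\alpha)$ on $\mathcal S$, and let $X$ be centred and more log-concave than $X_0$. Then:
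\begin{itemize}
\item[(i)] For every Borel set $A$ and every $p>0$,
\[
\PP(X\in A)\;\PP\Bigl(X\notin A+C_\alpha\bigl(\kappa\sqrt p\,S_2+p^{1/\alpha}S_\alpha\bigr)\Bigr)\le e^{-p}.
\]
\item[(ii)] If $\Gamma$ is a standard Gaussian vector in $\mathcal S$ independent of $X_0$, then for every convex function $\varphi\colon\mathcal S\to\RR$,
\[
\EE\varphi(X)\le\EE\varphi\bigl(C_\alpha(X_0+\kappa\Gamma)\bigr).
\]
\end{itemize}
The constant $C_\alpha$ depends on $\alpha$ only.
\end{theorem}

\begin{remark}
For $d=1$ and $X=X_0$, part (i) is Talagrand's inequality for product measures \cite{T}. Here the convex perturbation is arbitrary apart from the centring, and need not have any symmetry. The statement is false for $\alpha>2$: take $d=1$ and confine $X_0$ near the main diagonal, along which the variance is then of order $m^{1-2/\alpha}$.
\end{remark}

For the variance, the idea behind Theorem~\ref{main} gives the sharp constant.

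\begin{proposition}\label{var}
Let $X$ be log-concave, with a potential $V$ that is $C^2$ and has positive definite Hessian in the interior of its domain. Assume that $M=\EE\,(\nabla^2V(X))^{-1}$ is finite. Then for every Lipschitz function $f$,
\[
\mathrm{var}\,f(X)\le\EE\,\langle M\nabla f(X),\nabla f(X)\rangle .
\]
\end{proposition}

Equality holds for linear functions of a Gaussian vector. The Brascamp--Lieb inequality \cite{BL} has $(\nabla^2V(X))^{-1}$ in place of $M$. Veysseire's harmonic mean bound \cite{Ve} gives the Poincar\'e constant $\EE\Vert(\nabla^2V(X))^{-1}\Vert_{op}$, and the proposition moves the expectation inside the operator norm.

Section 2 constructs a path that exchanges two independent vectors while keeping their sum fixed, and estimates its velocity. Section 3 contains the proofs of Theorem~\ref{main}, Corollary~\ref{cor} and Proposition~\ref{var}. Theorem~\ref{harge} is proved in Section 4.

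Throughout, $C$ is a universal constant and $C_\alpha\ge1$ is a constant depending only on $\alpha$; both may change from line to line. We write $h$ for differential entropy. We use Gibbs' inequality
\begin{equation}\label{gibbs}
\int F\,d\nu\le H(\nu\,|\,\mu)+\log\int e^F\,d\mu ,
\end{equation}
in which equality holds when $\nu$ is proportional to $e^F\mu$.

\section{The exchange construction}

The starting point is that the law of a sum of two independent copies does not reveal which copy has been perturbed. This symmetry underlies the maximal correlation theorem of Dembo, Kagan and Shepp \cite{DKS}, and transport along the fibres of a sum appears in the work of Ball, Barthe and Naor \cite{BBN}. We combine the symmetry with McCann's displacement convexity \cite{Mc}.

Let $\eta=e^{-U}dy$ be the law of $N$. It is log-concave by Pr\'ekopa's theorem. Let $\lambda$ be the law of $\xi$, with $\lambda=\delta_0$ if $N=X$. In this section $\nu_0$ and $\nu_1$ have bounded densities with respect to $\mu$, and
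\[
\mathcal H=H(\nu_0\,|\,\mu)+H(\nu_1\,|\,\mu).
\]
Consider the following two probability measures on $\RR^n\times\RR^n$:
\[
\pi_0=\nu_0\otimes(\nu_1*\lambda),\qquad \pi_1=\nu_1\otimes(\nu_0*\lambda).
\]
They have bounded densities with respect to $\mu\otimes\eta$, hence bounded Lebesgue densities and moments of all orders. Under both, the sum of the two coordinates has law $\nu_0*\nu_1*\lambda$.

Let $S$ be a random vector with this law. For $i=0,1$ let $\rho_i^s$ be the conditional law under $\pi_i$ of the first coordinate, given that the sum equals $s$. For almost every $s$ both conditional laws have densities and finite second moments. Given $S=s$, draw $(Z_0,Z_1)$ from the optimal coupling of $\rho_0^s$ and $\rho_1^s$ for the quadratic cost. This coupling depends measurably on $s$, see \cite[Corollary 5.22]{V}. For $t\in[0,1]$ put
\[
u=Z_1-Z_0,\qquad Z_t=Z_0+tu,\qquad N_t=S-Z_t .
\]
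Let $\pi_t$ be the law of $(Z_t,N_t)$, which agrees with the previous notation at $t=0,1$. Define
\[
e(t)=H(\pi_t\,|\,\mu\otimes\eta).
\]

The vectors $Z_t$ and $N_t$ move with opposite velocities, so the motion of $Z_t$ can be charged to the convexity of $U$ at $N_t$. The first lemma shows that they stay nearly independent along the whole path.

\begin{lemma}\label{convex}
The functions $e(t)$ and $e(t)-\EE U(N_t)$ are finite and convex on $[0,1]$. Moreover $0\le e(t)\le\mathcal H$.
\end{lemma}

\begin{proof}
The map $(x,y)\mapsto(x,x+y)$ preserves volume. Hence
\[
h(\pi_t)=h(S)+\EE\,h(\rho_t^S),
\]
where $\rho_t^s$ is the law of $Z_t$ given $S=s$. The entropies $h(S)$, $h(\pi_0)$ and $h(\pi_1)$ are finite, and the second moments bound $h(\rho_t^S)$ from above by an integrable function of $S$. McCann's theorem states that differential entropy is concave along the linear interpolation of a quadratic optimal coupling. Thus $t\mapsto h(\rho_t^s)$ is concave for almost every $s$, and $t\mapsto h(\pi_t)$ is finite and concave.

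The potentials $V$ and $U$ are convex and bounded below, and they are integrable with respect to $\mu$ and $\eta$ respectively. So $\EE V(Z_t)$ and $\EE U(N_t)$ are finite at $t=0,1$, and therefore finite and convex on $[0,1]$. The first assertion follows from
\[
e(t)=-h(\pi_t)+\EE V(Z_t)+\EE U(N_t).
\]
Convolution with $\lambda$ does not increase relative entropy. Hence $e(0)$ and $e(1)$ are at most $\mathcal H$, and by convexity so is $e(t)$.
\end{proof}

In particular the law of $N_t$ is absolutely continuous with respect to $\eta$, so $U$ is almost surely differentiable at $N_t$.

\begin{lemma}\label{gap}
If $e$ is differentiable at $t\in(0,1)$, then for $r\in\{0,1\}$,
\[
\EE\,D_U(N_t,N_r-N_t)\le e(r)-e(t)-(r-t)\,e'(t).
\]
\end{lemma}

\begin{proof}
Let $g(s)=\EE U(N_s)$. Almost surely, $s\mapsto U(N_s)$ is a finite convex function on $[0,1]$ which is differentiable at $t$. Its difference quotients at $t$ lie between those corresponding to $s=0$ and $s=1$, which are integrable. By dominated convergence, $g'(t)=\EE\langle\nabla U(N_t),N_1-N_0\rangle$. The left-hand side of the lemma therefore equals
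\[
g(r)-g(t)-(r-t)\,g'(t).
\]
By Lemma~\ref{convex} the function $e-g$ is convex, so it lies above its tangent at $t$. This is the required inequality.
\end{proof}

Let $v_t(x)=\EE(u\mid Z_t=x)$, in a version that is Borel in $(t,x)$. The next proposition is the central estimate. It concerns this mean velocity, and not $u$ itself: once $Z_t$ is given, a test direction is frozen while $N_t$ is still nearly typical.

\begin{proposition}\label{velocity}
We have
\[
\int_0^1\EE\,\Psi^*\Bigl(\frac{v_t(Z_t)}{2}\Bigr)\,dt\le2\mathcal H .
\]
\end{proposition}

\begin{proof}
Let $\theta\colon\RR^n\to\RR^n$ be a Borel map taking finitely many values, at each of which $\Psi$ is finite. By \eqref{psi}, for either choice of sign,
\[
\iint\exp\Bigl(D_U^*\bigl(y,\pm\theta(x)\bigr)-\Psi\bigl(\theta(x)\bigr)\Bigr)\,\eta(dy)\,\mu(dx)\le1 .
\]
So \eqref{gibbs}, applied to $\pi_t$ and $\mu\otimes\eta$, gives
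\begin{equation}\label{decouple}
\EE\,D_U^*\bigl(N_t,\pm\theta(Z_t)\bigr)\le\EE\,\Psi\bigl(\theta(Z_t)\bigr)+e(t).
\end{equation}

Let $t\in(0,1/2)$ be a point at which $e$ is differentiable. We compare $N_t$ with the more distant end of the path. Since $N_1-N_t=-(1-t)u$, the definition of $D_U^*$ shows that
\[
(1-t)\langle\theta(Z_t),u\rangle\le D_U^*\bigl(N_t,-\theta(Z_t)\bigr)+D_U(N_t,N_1-N_t).
\]
Take expectations and apply \eqref{decouple} and Lemma~\ref{gap}. The terms $e(t)$ cancel, leaving
\[
(1-t)\,\EE\langle\theta(Z_t),v_t(Z_t)\rangle\le\EE\,\Psi\bigl(\theta(Z_t)\bigr)+\mathcal H-(1-t)\,e'(t).
\]
Divide by $2(1-t)$, which is at least $1$. As $\Psi$ and $\mathcal H$ are nonnegative, we get
\begin{equation}\label{tested}
\EE\Bigl(\bigl\langle\theta(Z_t),\tfrac12v_t(Z_t)\bigr\rangle-\Psi\bigl(\theta(Z_t)\bigr)\Bigr)\le\mathcal H-\tfrac12e'(t).
\end{equation}

Choose points $\theta_1=0,\theta_2,\dots$ such that the pairs $(\theta_j,\Psi(\theta_j))$ are dense in the graph of $\Psi$ over its domain. Then $\Psi^*(z)=\sup_j\{\langle\theta_j,z\rangle-\Psi(\theta_j)\}$. In \eqref{tested}, let $\theta(x)$ be the best among $\theta_1,\dots,\theta_k$ for $z=v_t(x)/2$. Letting $k$ tend to infinity, monotone convergence yields
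\[
\EE\,\Psi^*\bigl(\tfrac12v_t(Z_t)\bigr)\le\mathcal H-\tfrac12e'(t)\qquad\text{for almost every }t\in(0,\tfrac12).
\]
For $t>1/2$ we use $N_0-N_t=tu$ and the other sign in \eqref{decouple}. The same argument gives
\[
\EE\,\Psi^*\bigl(\tfrac12v_t(Z_t)\bigr)\le\mathcal H+\tfrac12e'(t)\qquad\text{for almost every }t\in(\tfrac12,1).
\]
Since $e$ is convex with values in $[0,\mathcal H]$, both $-\int_0^{1/2}e'$ and $\int_{1/2}^1e'$ are at most $\mathcal H$. Integrating in $t$ finishes the proof.
\end{proof}

\section{Proof of the main theorem}

To pass from a velocity field to a coupling we use the superposition principle \cite[Theorem 8.2.1]{AGS}, in the following form.

\begin{lemma}\label{superposition}
Let $(m_t)_{t\in[0,1]}$ be a weakly continuous family of probability measures on $\RR^n$, and let $v$ be a Borel vector field. Assume that $\partial_tm_t+\mathrm{div}(v_tm_t)=0$ in the sense of distributions, and that $\int_0^1\int\Vert v_t\Vert_2^2\,dm_t\,dt<\infty$. Then there is a random absolutely continuous curve $(Y_t)_{t\in[0,1]}$ such that $Y_t$ has law $m_t$ for every $t$ and, almost surely, $\dot Y_t=v_t(Y_t)$ for almost every $t$.
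\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $\nu_0$ and $\nu_1$ have bounded densities with respect to $\mu$, and use the construction of Section 2. Let $m_t$ be the law of $Z_t$. For every smooth compactly supported function $\phi$,
\[
\frac d{dt}\EE\phi(Z_t)=\EE\langle\nabla\phi(Z_t),u\rangle=\int\langle\nabla\phi,v_t\rangle\,dm_t .
\]
Also $\int\Vert v_t\Vert_2^2\,dm_t\le\EE\Vert u\Vert_2^2<\infty$. Lemma~\ref{superposition} thus provides a curve $(Y_t)$ whose endpoints have laws $\nu_0$ and $\nu_1$. The function $\Psi^*$ is convex and lower semicontinuous, and it vanishes at $0$. By Jensen's inequality and Proposition~\ref{velocity},
\[
\EE\,\Psi^*\Bigl(\frac{Y_1-Y_0}4\Bigr)\le\frac12\,\EE\,\Psi^*\Bigl(\frac{Y_1-Y_0}2\Bigr)\le\frac12\int_0^1\EE\,\Psi^*\Bigl(\frac{v_t(Y_t)}2\Bigr)\,dt\le\mathcal H .
\]

In general we may assume that both relative entropies are finite. Truncate the two densities at level $k$ and normalize them. The resulting measures converge to $\nu_0$ and $\nu_1$, and their relative entropies converge as well. The couplings just constructed form a tight sequence. Any weak limit point satisfies \eqref{main-ineq}, because $\Psi^*$ is nonnegative and lower semicontinuous.

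Finally, let $f,g$ be bounded Borel functions with $g(y)-f(x)\le\Psi^*((y-x)/4)$. Take $\nu_0$ and $\nu_1$ proportional to $e^{-f}\mu$ and $e^g\mu$. By the equality case of \eqref{gibbs} and by \eqref{main-ineq},
\[
\log\EE e^{g(X)}+\log\EE e^{-f(X)}=\EE\bigl(g(Y_1)-f(Y_0)\bigr)-H(\nu_0\,|\,\mu)-H(\nu_1\,|\,\mu)\le0,
\]
which is \eqref{tau}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (i), we may assume that both probabilities are positive. Let $\nu_0$ and $\nu_1$ be $\mu$ conditioned on $A$ and on the complement of $A+4B_p$. Then the left-hand side of \eqref{main-ineq} is at least $p$, and the right-hand side is minus the logarithm of the product of the two probabilities.

For (ii), put $s_p=\sup_{x\in B_p}\Vert x\Vert$, which we may assume finite. Convexity of $\Psi^*$ gives
\[
\Vert x\Vert\le s_p\Bigl(1+\frac{\Psi^*(x)}p\Bigr)\qquad\text{whenever }\Psi^*(x)<\infty .
\]
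Let $r>0$ and suppose that the set $A=\{f>\EE f(X)+4(1+r)s_p\}$ has positive measure. Apply \eqref{main-ineq} to $\nu_0=\mu$ and to $\mu$ conditioned on $A$. We obtain
\[
4(1+r)s_p<\EE\Vert Y_1-Y_0\Vert\le4s_p\Bigl(1-\frac{\log\mu(A)}p\Bigr),
\]
so $\mu(A)\le e^{-rp}$. The same holds for $-f$. Integrating these two tail estimates gives (ii).

For (iii), fix $z\in\RR^n$. Then $\langle\nabla f,z\rangle\le p+\Psi^*(z/4)$ almost everywhere, and hence $f(x+z)-f(x)\le p+\Psi^*(z/4)$ for every $x$. By \eqref{main-ineq} with $\nu_0=\mu$,
\[
\int f\,d\nu-H(\nu\,|\,\mu)\le\EE f(X)+p
\]
for every $\nu$ with bounded density with respect to $\mu$. The supremum of the left-hand side over such $\nu$ is $\log\EE e^{f(X)}$.
\end{proof}

For the variance no path is needed, and we apply the Brascamp--Lieb inequality directly on the fibres of the sum.

\begin{proof}[Proof of Proposition~\ref{var}]
Let $X'$ be an independent copy of $X$. Given $X+X'=s$, the vector $X$ has potential $V(x)+V(s-x)$, up to an additive constant. This conditional law is invariant under $x\mapsto s-x$, so the function $f(x)-f(s-x)$ has conditional mean zero. Put
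\[
a=\nabla f(X),\quad a'=\nabla f(X'),\quad Q=\nabla^2V(X),\quad Q'=\nabla^2V(X').
\]
Applying the Brascamp--Lieb inequality conditionally and averaging over $s$, we get
\[
2\,\mathrm{var}\,f(X)=\EE\bigl(f(X)-f(X')\bigr)^2\le\EE\,\bigl\langle(Q+Q')^{-1}(a+a'),a+a'\bigr\rangle .
\]
We now pair each gradient with the Hessian at the other point:
\[
\begin{split}
\bigl\langle(Q+Q')^{-1}(a+a'),a+a'\bigr\rangle
&=\sup_z\bigl\{2\langle a,z\rangle-\langle Q'z,z\rangle+2\langle a',z\rangle-\langle Qz,z\rangle\bigr\}\\
&\le\langle Q'^{-1}a,a\rangle+\langle Q^{-1}a',a'\rangle .
\end{split}
\]
By independence, each of the last two terms has expectation $\EE\langle Ma,a\rangle$.
\end{proof}

\section{Application to Matrix Potentials and to Convex Comparison}

We now prove Theorem~\ref{harge}. Let $q=\alpha/(\alpha-1)>2$, and for $x,\theta\in\mathcal S$ put
\[
V_0(x)=\frac1\alpha\,\tr|x|^\alpha,\qquad\Phi(\theta)=\kappa^2\,\tr\,\theta^2+\tr|\theta|^q .
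\]
The theorem will follow from the estimate
\begin{equation}\label{goal}
\Psi_X(\theta)\le\Phi(C_\alpha\theta).
\end{equation}
We need four standard facts about symmetric matrices $x,y$.
\begin{itemize}
\item[(a)] If $\sum_kf_k(s)g_k(t)\ge0$ for all real $s,t$, then $\sum_k\tr\bigl(f_k(x)g_k(y)\bigr)\ge0$. Indeed, the trace of a product of two spectral projections is nonnegative.
\item[(b)] If $x,y\ge0$, $0<s\le1$ and $r\ge1$, then $\Vert(x+y)^s-x^s\Vert_r\le\Vert y^s\Vert_r$ \cite[Theorem X.1.3]{Bh}.
\item[(c)] For $1<r<\infty$, the map $x\mapsto|x|$ is Lipschitz for $\Vert\cdot\Vert_r$, with a constant depending only on $r$ \cite{Da}.
\item[(d)] $V_0(x+y)+V_0(x-y)\le2V_0(x)+2V_0(y)$ \cite{McC}.
\end{itemize}

\begin{lemma}\label{matrix}
There is a constant $L$, depending only on $\alpha$, such that for all $x,\theta\in\mathcal S$,
\[
D_{V_0}^*(x,\theta)\le L\,\tr\bigl(|x|^{2-\alpha}\theta^2\bigr)+L\,\tr|\theta|^q .
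\]
\end{lemma}

\begin{proof}
We have $V_0^*(z)=\tr|z|^q/q$. The matrix $z=\nabla V_0(x)$ satisfies $\nabla V_0^*(z)=x$ and $|z|^{q-2}=|x|^{2-\alpha}$, and
\[
D_{V_0}^*(x,\theta)=V_0^*(z+\theta)-V_0^*(z)-\langle\theta,\nabla V_0^*(z)\rangle .
\]
Put $z_t=z+t\theta$ and $\phi(t)=\tr(|z_t|^{q-2}\theta^2)$. Work in an eigenbasis of $z_t$, with eigenvalues $\lambda_i$, and let $m_{ij}=\max(|\lambda_i|,|\lambda_j|)$. The second derivative of $t\mapsto V_0^*(z_t)$ is the sum of the $\theta_{ij}^2$, weighted by the divided differences of $\lambda\mapsto\mathrm{sgn}(\lambda)|\lambda|^{q-1}$. It is therefore at most
\[
(q-1)\sum_{i,j}m_{ij}^{q-2}\theta_{ij}^2\le2(q-1)\phi(t).
\]
By Taylor's formula, it remains to prove that for $t\in[0,1]$,
\begin{equation}\label{phi}
\phi(t)\le C_\alpha\bigl(\phi(0)+\tr|\theta|^q\bigr).
\end{equation}

Suppose that $q\le4$ and let $s=q/2-1\in(0,1]$. Since $z_t^2\le2(z^2+\theta^2)$ and the power $s$ is operator monotone,
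\[
\phi(t)\le2\,\tr\bigl((z^2+\theta^2)^s\theta^2\bigr)\le2\phi(0)+2\bigl\Vert(z^2+\theta^2)^s-|z|^{2s}\bigr\Vert_{q/(q-2)}\,\Vert\theta^2\Vert_{q/2}.
\]
By (b) the last term is at most $2\,\tr|\theta|^q$, which gives \eqref{phi}.

Suppose now that $q>4$. The divided differences of $\lambda\mapsto|\lambda|^{q-2}$ are at most $(q-2)m_{ij}^{q-3}$ in absolute value. Hence
\[
\begin{split}
\phi'(t)&\le(q-2)\sum_{i,j}m_{ij}^{q-3}\,|\theta_{ij}|\,|(\theta^2)_{ij}|
\le\frac{q-2}2\sum_{i,j}\Bigl(m_{ij}^{q-2}\theta_{ij}^2+m_{ij}^{q-4}(\theta^2)_{ij}^2\Bigr)\\
&\le(q-2)\Bigl(\phi(t)+\tr\bigl(|z_t|^{q-4}\theta^4\bigr)\Bigr).
\end{split}
\]
By (a), the last trace is at most $\phi(t)+\tr|\theta|^q$. Gronwall's lemma gives \eqref{phi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{harge}]
Let $V$ be the potential of $X$. Since $V-V_0$ is convex, we have $D_V\ge D_{V_0}$, and so $D_V^*\le D_{V_0}^*$. Lemma~\ref{matrix} yields
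\begin{equation}\label{start}
\Psi_X(\theta)\le L\,\tr|\theta|^q+\log\EE\exp\Bigl(L\,\tr\bigl(|X|^{2-\alpha}\theta^2\bigr)\Bigr).
\end{equation}
We bound the last term by the concentration that Theorem~\ref{main} provides, and then solve the resulting inequality.

Let $K\ge1$ be the smallest number such that $\Psi_X(4\theta)\le\Phi(K\theta)$ for all $\theta$. We first check that it is finite. The function $V-V_0$ has an affine minorant, so $\EE e^{V_0(X)/2}<\infty$. It follows from \eqref{start} that $\Psi_X(\theta)=O(\tr\,\theta^2)$ near the origin. By Young's inequality and (a),
\[
L\,\tr\bigl(|x|^{2-\alpha}\theta^2\bigr)\le\tfrac12V_0(x)+C_\alpha\tr|\theta|^q ,
\]
so also $\Psi_X(\theta)=O(1+\tr|\theta|^q)$ on $\mathcal S$. The implied constants may depend on $X$, but these two bounds show that $K<\infty$.

By Corollary~\ref{cor} (iii), every Lipschitz function $F$ on $\mathcal S$ satisfies
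\begin{equation}\label{apriori}
\log\EE e^{F(X)}\le\EE F(X)+\operatorname*{ess\,sup}_x\Phi\bigl(K\nabla F(x)\bigr).
\end{equation}
Applying this to small linear functions shows that $\mathrm{cov}(X)\le2K^2\kappa^2\,\mathrm{id}$. Every orthonormal basis $(b_k)$ of $\mathcal S$ satisfies $\sum_kb_k^2=\frac{d+1}2I$, where $I$ is the identity matrix. Choose one that diagonalizes the covariance. As $X$ is centred, we find $\EE X^2\le2K^2\kappa^2d\,I$. Since $\kappa^2d=d^{2/\alpha}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{mean}
\EE|X|\le\sqrt2\,Kd^{1/\alpha}I .
\end{equation}

Fix $\theta\in\mathcal S$ and define two matrices commuting with it,
\[
R=K\bigl(d^{1/\alpha}I+|\theta|^{q-1}\bigr),\qquad T=\theta^2R^{1-\alpha}.
\]
For $s\ge0$ and $r>0$ we have $s^{2-\alpha}\le r^{2-\alpha}+r^{1-\alpha}s$. By (a) it follows that
\begin{equation}\label{split}
\tr\bigl(|x|^{2-\alpha}\theta^2\bigr)\le\tr\bigl(\theta^2R^{2-\alpha}\bigr)+\tr\bigl(T|x|\bigr).
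\end{equation}
The identities $(q-1)(2-\alpha)=q-2$ and $(q-1)(\alpha-1)=1$ give
\[
\tr\bigl(\theta^2R^{2-\alpha}\bigr)\le K^{2-\alpha}\Phi(\theta),\qquad
0\le T\le K^{1-\alpha}d^{1/\alpha-1}\theta^2,\qquad
T\le K^{1-\alpha}|\theta| .
\]
Let $F(x)=L\,\tr(T|x|)$. The second of these bounds and \eqref{mean} show that
\[
\EE F(X)\le\sqrt2\,LK^{2-\alpha}\Phi(\theta).
\]
The third one, together with H\"older's inequality and (c) for the exponents $2$ and $\alpha$, shows that almost everywhere
\[
\Vert\nabla F\Vert_2\le C_\alpha K^{1-\alpha}\Vert\theta\Vert_2,\qquad
\Vert\nabla F\Vert_q\le C_\alpha K^{1-\alpha}\Vert\theta\Vert_q .
\]
Combine \eqref{start}, \eqref{split} and \eqref{apriori}. Using $r\Phi(\theta)\le\Phi(r\theta)$ for $r\ge1$, we arrive at
\[
\Psi_X(\theta)\le C_\alpha K^{2-\alpha}\Phi(\theta)+\Phi\bigl(C_\alpha K^{2-\alpha}\theta\bigr)\le\Phi\bigl(C_\alpha K^{2-\alpha}\theta\bigr).
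\]
By the minimality of $K$, this forces $K\le4C_\alpha K^{2-\alpha}$. Since $\alpha>1$, the number $K$ is bounded in terms of $\alpha$ alone. This proves \eqref{goal}.

The function $\Phi^*$ is the infimum convolution of $\Vert\cdot\Vert_2^2/(4\kappa^2)$ and of $\Vert\cdot\Vert_\alpha^\alpha$ times a constant depending on $\alpha$. So \eqref{goal} implies
\[
B_p\subset C_\alpha\bigl(\kappa\sqrt p\,S_2+p^{1/\alpha}S_\alpha\bigr),
\]
and part (i) follows from Corollary~\ref{cor} (i).

For part (ii), let $y\in\mathcal S$. A translation of the variable gives
\[
\EE e^{\langle\theta,X_0\rangle}=\EE\exp\bigl(\langle\theta,X_0+y\rangle-V_0(X_0+y)+V_0(X_0)\bigr)\ge\exp\bigl(\langle\theta,y\rangle-V_0(y)\bigr),
\]
where the inequality uses Jensen's inequality, the symmetry of $X_0$, and (d). Optimizing over $y$ yields $\Lambda_{X_0}(\theta)\ge\tr|\theta|^q/q$, and therefore $\Lambda_{X_0+\kappa\Gamma}\ge\Phi/q$. By Corollary~\ref{cor} (iii) and \eqref{goal},
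\[
\Lambda_X(\theta)\le\Psi_X(4\theta)\le\Lambda_{X_0+\kappa\Gamma}(C_\alpha\theta).
\]
It remains to apply Zhao's comparison theorem \cite{Zhao}, in the form proved in \cite[Theorem 1.2]{BM}. It states that if $W,W'$ are centred integrable vectors, $W'$ is log-concave and $\Lambda_W\le\Lambda_{W'}$, then $\EE\varphi(W)\le\EE\varphi(64\,W')$ for every finite convex function $\varphi$. Taking $W=X$ and $W'=C_\alpha(X_0+\kappa\Gamma)$ gives (ii).
\end{proof}

\end{document}
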